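\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{assumption}{Assumption}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\dist}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mm}{\mathbf{M}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\mus}{\mu^*}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\normop}[1]{\left\lVert#1\right\rVert_{\textup{op}}}
\newcommand{\inprod}[2]{\left\langle#1,#2\right\rangle}
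\newcommand{\Par}[1]{\left(#1\right)}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Partition}{\mathsf{RandomPartition}}
\newcommand{\Decode}{\mathsf{ListDecode}}

\title{List-Decodable Mean Estimation in Nearly-Linear Time\\ via Random Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In list-decodable mean estimation we see $n$ points in $\R^d$, only an $\alpha$-fraction of which come from a distribution with covariance at most $\id$, and must produce $O(1/\alpha)$ guesses for its mean. Diakonikolas, Kane, Kongsgaard, Li, and Tian obtained error $O(\alpha^{-1/2}\log \alpha^{-1})$ in time $O(n^{1+\eps_0}d)$ for every fixed $\eps_0>0$. We give a short proof of their theorem in a stronger form: the error is the optimal $O(\alpha^{-1/2})$ and the time is $O(nd\log^4 n)$. The same algorithm clusters mixtures of $k$ bounded-covariance distributions in time $O(nd\log^4 n)$, under the optimal separation.

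We replace the multifilter by a single operation. Whenever a set has large variance in some direction, we cut it at a random threshold and keep both sides. Points are never duplicated, reweighted, or discarded, and a telescoping sum shows that most inliers stay together.
\end{abstract}

\section{Introduction}\label{sec:intro}

We give a new and simpler proof of the main theorem of \cite{DKKLT22}, on fast mean estimation when most of the data is corrupted, and of its application to clustering. We first recall the two problems.

\paragraph{List-decodable mean estimation.}
Suppose an $\alpha$-fraction of a dataset is drawn from a distribution $\dist$ of bounded covariance, and an adversary supplies the rest. The adversary can imitate about $1/\alpha$ other distributions, so one asks for a list of $O(1/\alpha)$ vectors, some member of which is near the mean of $\dist$. The first polynomial-time algorithm was given in \cite{CSV17}. Faster ones followed \cite{DKK20,CMY20,DKKLT21}, and \cite{DKKLT22} reached almost-linear time for all $\alpha$.

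\paragraph{Clustering mixture models.}
Given samples from a mixture of $k$ distributions with well-separated means, we wish to group them by component. Each component can play the role of $\dist$ above, and in this way \cite{DKKLT22} obtained a clustering algorithm that avoids $k$-PCA.

\medskip
The proof in \cite{DKKLT22} passes through a long chain of subroutines, and it trades runtime against a logarithmic loss in the error. We ask whether this is needed.

\begin{question}\label{qn:main}
Is there a short proof that list-decodable mean estimation can be solved in time close to linear?
\end{question}

\subsection{Our results}

Our answer to Question~\ref{qn:main} also removes the tradeoff. As in \cite{DKKLT22}, the scale $\sigma$ is known.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:intro}
Let $\alpha\in(0,1)$, and let $\dist$ be a distribution on $\R^d$ with mean $\mus$ and covariance at most $\sigma^2\id$. Suppose that among $n=\Omega(d/\alpha)$ points, $\alpha n$ are i.i.d.\ samples from $\dist$ and the others are arbitrary. In time $O(nd\log^4 n)$ one can compute a list $L$ of at most $8/\alpha$ vectors such that, with probability at least $1-n^{-10}-e^{-\alpha n/64}$,
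\[\min_{\hat\mu\in L}\norm{\hat\mu-\mus}_2=O\Par{\frac{\sigma}{\sqrt\alpha}}.\]
\end{theorem}

This implies Theorem~3 of \cite{DKKLT22}, whose runtime is $O(n^{1+\eps_0}d)$ and whose error is larger by a factor of $\log\alpha^{-1}$. The error in Theorem~\ref{thm:intro} is optimal up to a constant for $\alpha<\frac12$ \cite{DKS18}.

\begin{theorem}[informal, see Theorem~\ref{thm:cluster}]\label{thm:introcluster}
Consider $n=\Omega(dk)$ samples from a uniform mixture of $k$ distributions with covariances at most $\sigma^2\id$, whose means are pairwise at least $C\sigma\sqrt k$ apart for a large constant $C$. With high probability, $99\%$ of the samples can be clustered correctly in time $O(nd\log^4 n)$.
\end{theorem}

This implies Theorem~4 of \cite{DKKLT22}, which needs separation $\Omega(\sigma\sqrt k\log k)$ and time $O(n^{1+\eps_0}\max(k,d))$. Theorem~\ref{thm:cluster} allows unequal weights and outliers, as their Corollary~9 does. We do not treat their refinements for sub-Gaussian or bounded-fourth-moment components.

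\subsection{Technical overview}

Take $\sigma=1$. For a subset $P$ of the data, let $\mm_P$ be its covariance multiplied by $|P|/n$. If $P$ holds most of the inliers and $\normop{\mm_P}=O(1)$, then its mean is within $O(\alpha^{-1/2})$ of $\mus$. The task is to find such a set.

\paragraph{The multifilter approach.}
The algorithm of \cite{DKKLT22} splits a set into two \emph{overlapping} sets, so that one of them is sure to keep nearly all of the inliers. Overlap duplicates points, so a split is allowed only if it decreases the potential $\sum_P|P|^{1+\beta}$. One must then search for an allowed split, derive tail bounds when there is none, and remove the tails with a separate randomized filter. The data is also preprocessed to bound its diameter, and the final list is pruned.

\paragraph{Cutting without overlap.}
We project $P$ on a line, center it, and cut at a random point $\tau$ with density proportional to $|\tau|$. Follow the side containing $\mus$. If $\mm_P$ exceeds $R^2$ in the chosen direction, the expected fraction of the inliers lost is at most $12/R$ times the expected decrease of $\sqrt{|P|/n}$ (Lemma~\ref{lem:cut}). These losses telescope to $12/R$, however many cuts are made and however their directions are chosen. So $R$ can be a constant. Since the sets always partition the data, a pass over all of them costs $O(nd)$.

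\paragraph{Raising the exponent.}
In round $t$ we cut each set $P$ along directions drawn from $\Nor(0,\mm_P^t)$. Every resulting piece $Q$ satisfies $\Tr(\mm_Q^{t+1})\le 4R^2\Tr(\mm_P^t)$. The induction starts from $\Tr(\id)=d$, so it needs no bound on the diameter, and $O(\log d)$ rounds bound the operator norm. This already solves the problem with constant probability. A vote among independent runs gives high probability.

\subsection{Related work}

The closest work is \cite{DKKLT22}, which contains the only earlier proof of the theorem that we know. From it we take the use of subsets and unnormalized covariances, the trace-of-a-power potential, and the sketch that reduces this potential to one-dimensional problems. Fact~\ref{fact:trace} is due to \cite{JLT20}. An exponent that increases in stages was used for robust PCA in \cite{DKPP23}. The multifilter originates in \cite{DKS18,DKK20}, and the latter paper poses $\tO(nd)$ time as an open problem.

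A random threshold with linear density appears in the second-moment filter of \cite{DKKLMS17}, which treats a minority of outliers and deletes the points beyond the threshold. Similar cuts relate squared distances to separation probabilities in explainable $k$-means \cite{MS21,GJPS21}. Random partitions, in the form of padded decompositions, were used for list decoding in \cite{CSV17}. Comparing the surviving inliers with the square root of the surviving mass is the idea behind the saturation condition of \cite{DKKLT21}. Our vote is a variant of the median trick, and its greedy order is modeled on \cite{CKMN01}. Clustering at optimal separation was already possible in polynomial time; see \cite{DKLP23}, which also handles components of different unknown scales.

\subsection{Organization}

Section~\ref{sec:prelims} collects four standard facts. Section~\ref{sec:main} proves Theorem~\ref{thm:intro}, and Section~\ref{sec:cluster} proves Theorem~\ref{thm:introcluster}.

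\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}

The data is $\{X_i\}_{i\in T}\subset\R^d$, with $|T|=n\ge2$. For nonempty $P\subseteq T$, put
\begin{equation}\label{eq:mdef}
\begin{gathered}
\mu_P:=\frac1{|P|}\sum_{i\in P}X_i,\\
\mm_P:=\frac1n\sum_{i\in P}(X_i-\mu_P)(X_i-\mu_P)^\top=\frac1{2n|P|}\sum_{i,i'\in P}(X_i-X_{i'})(X_i-X_{i'})^\top.
\end{gathered}
\end{equation}
Expanding the square shows that for every $x\in\R^d$,
\begin{equation}\label{eq:shift}
\frac1n\sum_{i\in P}(X_i-x)(X_i-x)^\top=\mm_P+\frac{|P|}n(\mu_P-x)(\mu_P-x)^\top.
\end{equation}
We write $\inprod{\ma}{\mb}:=\Tr(\ma\mb)$ and $\ma^0:=\id$. The parts of a partition are called \emph{cells}. Arithmetic operations, square roots, and scalar uniform or Gaussian samples have unit cost. We work under the usual deterministic condition on the inliers.

\begin{assumption}\label{assume:s}
There are $S\subseteq T$ with $|S|\ge\alpha n$ and $\mus\in\R^d$ such that
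\[\frac1{|S|}\sum_{i\in S}(X_i-\mus)(X_i-\mus)^\top\preceq\id.\]
\end{assumption}

By \eqref{eq:shift}, this assumption gives $\mm_S\preceq\id$ and $\norm{\mu_S-\mus}_2\le1$.

\subsection{Technical tools}

\begin{fact}\label{fact:subset}
If $\emptyset\ne Q\subseteq P$, then $\mm_Q\preceq\mm_P$ and $\norm{\mu_Q-\mu_P}_2^2\le\frac n{|Q|}\normop{\mm_P}$.
\end{fact}
\begin{proof}
Apply \eqref{eq:shift} to $Q$ with $x=\mu_P$. The left side is at most $\mm_P$, hence so is each term on the right.
\end{proof}

\begin{fact}\label{fact:trace}
If $\ma\succeq\mb\succeq\mathbf 0$ and $t\ge0$ is an integer, then $\Tr(\mb^{t+1})\le\inprod{\ma^t}{\mb}$.
\end{fact}
\begin{proof}
Let $u$ be a unit eigenvector of $\mb$ with eigenvalue $\lambda$. Jensen's inequality in the eigenbasis of $\ma$ gives $u^\top\ma^tu\ge(u^\top\ma u)^t\ge\lambda^t$. Multiply by $\lambda$ and sum over an orthonormal eigenbasis of $\mb$.
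\end{proof}

The next fact is the Chernoff bound for a $\chi^2$ variable with $N$ degrees of freedom.

\begin{fact}\label{fact:chi}
Fix $u\in\R^d$ and let $v_1,\dots,v_N\sim\Nor(0,\ma)$ be independent. With probability at least $1-2e^{-N/12}$,
\[\frac12\,u^\top\ma u\le\frac1N\sum_{j\in[N]}\inprod{v_j}{u}^2\le2\,u^\top\ma u.\]
\end{fact}

The last fact serves only to pass from i.i.d.\ samples to Assumption~\ref{assume:s}, as it does in \cite{DKKLT22}.

\begin{fact}[Proposition B.1, \cite{CSV17}]\label{fact:csv}
Let $\eta\in(0,1)$, and draw $m$ independent samples from a distribution on $\R^d$ with mean $\mus$ and covariance at most $\sigma^2\id$. With probability at least $1-e^{-\eta^2m/16}$, some set $S$ of at least $(1-\eta)m$ of them satisfies
\[\frac1{|S|}\sum_{i\in S}(X_i-\mus)(X_i-\mus)^\top\preceq\frac{4\sigma^2}{\eta}\Par{1+\frac d{(1-\eta)m}}\id.\]
\end{fact}

\section{Fast list decoding via random cuts}\label{sec:main}

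Our main subroutine, $\Partition$, divides the data into cells of bounded covariance. We prove its correctness in Sections~\ref{ssec:partition} and~\ref{ssec:cut}, bound its runtime in Section~\ref{ssec:runtime}, and amplify its success probability in Section~\ref{ssec:full}.

\subsection{Reducing \texorpdfstring{$\Partition$}{RandomPartition} to a single cut}\label{ssec:partition}

$\Partition$ chooses directions, and $\Split$ cuts along a given direction until every piece has small variance in it. Neither uses $\alpha$.

\begin{algorithm}[ht!]
\caption{$\Partition(T,R,\delta)$}\label{alg:partition}
\begin{algorithmic}[1]
\STATE \textbf{Input:} dataset $T$, $R\ge1$, $\delta\in(0,1)$. \textbf{Output:} a partition of $T$.
\STATE $D\gets\lceil\log_2(2d)\rceil$, $N\gets\lceil12\ln(2Dn(n+d)/\delta)\rceil$, $\cP_0\gets\{T\}$
\FOR{$t=0,\dots,D-1$}
\FOR{$P\in\cP_t$}
\STATE Draw $v_1,\dots,v_N\sim\Nor(0,\mm_P^t)$ independently, and set $\cQ_P\gets\{P\}$
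\STATE For $j=1,\dots,N$ in turn, set $\cQ_P\gets\bigcup_{Q\in\cQ_P}\Split(Q,v_j,R)$
\ENDFOR
\STATE $\cP_{t+1}\gets\bigcup_{P\in\cP_t}\cQ_P$
\ENDFOR
\RETURN $\cP_D$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht!]
\caption{$\Split(P,v,R)$}\label{alg:split}
\begin{algorithmic}[1]
\STATE \textbf{Input:} nonempty $P\subseteq T$, $v\in\R^d$, $R\ge1$.
\STATE \textbf{Output:} a partition of $P$ into cells $Q$ with $v^\top\mm_Qv\le R^2\norm v_2^2$.
\STATE \textbf{if} $v^\top\mm_Pv\le R^2\norm v_2^2$ \textbf{then return} $\{P\}$
\STATE $Y_i\gets\inprod v{X_i-\mu_P}$ for $i\in P$, $\;a\gets\min_iY_i$, $\;b\gets\max_iY_i$
\STATE Draw $\tau\in(a,b)$ with density proportional to $|\tau|$
\STATE $P^-\gets\{i\in P: Y_i\le\tau\}$, $\;P^+\gets P\setminus P^-$
\RETURN $\Split(P^-,v,R)\cup\Split(P^+,v,R)$
\end{algorithmic}
\end{algorithm}

We call the passage from $P$ to $(P^-,P^+)$ a \emph{cut}. At a cut the $Y_i$ sum to zero and do not all vanish, so $a<0<b$ and both sides are nonempty. In particular, $\Split$ terminates. The \emph{side of $\mus$} is $P^-$ if $\inprod v{\mus-\mu_P}\le\tau$, and $P^+$ otherwise. The following lemma, proved in Section~\ref{ssec:cut}, is the main step of the paper.

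\begin{lemma}\label{lem:cut}
Let $(S,\mus)$ satisfy Assumption~\ref{assume:s}. Suppose $\Split(P,v,R)$ cuts $P$, and let $P'$ be the side of $\mus$. Then, over the choice of $\tau$,
\[\E\,\big|S\cap(P\setminus P')\big|\le\frac{12|S|}R\;\E\left[\sqrt{\frac{|P|}n}-\sqrt{\frac{|P'|}n}\right].\]
\end{lemma}

\begin{proposition}\label{prop:partition}
The output $\cP$ of $\Partition(T,R,\delta)$ has the following properties.
\begin{enumerate}
\item[(a)] For every $(S,\mus)$ satisfying Assumption~\ref{assume:s}, $\;\E\min_{P\in\cP}|S\setminus P|\le\frac{12}R|S|$.
\item[(b)] With probability at least $1-\delta$, every $P\in\cP$ has $\normop{\mm_P}\le8R^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Part (a).} Let $P_0=T$. If the algorithm ever cuts $P_m$, let $P_{m+1}$ be the side of $\mus$. Otherwise let $P_{m+1}=P_m$. Every cut shrinks the set, so $P_n\in\cP$. Apply Lemma~\ref{lem:cut} to each cut in this chain, conditioned on everything drawn before its threshold. Summing,
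\[\E\,|S\setminus P_n|\le\frac{12|S|}R\;\E\sum_{m=0}^{n-1}\Par{\sqrt{\frac{|P_m|}n}-\sqrt{\frac{|P_{m+1}|}n}}\le\frac{12|S|}R.\]

\textit{Part (b).} For each $t$ and $P\in\cP_t$, condition on the past and apply Fact~\ref{fact:chi} with $\ma=\mm_P^t$ to the vectors $X_i-X_{i'}$ for $i,i'\in P$, and to the $d$ standard basis vectors. There are at most $Dn(n+d)$ applications in total, so all succeed with probability at least $1-\delta$. In that case every $Q\in\cP_{t+1}$ contained in $P\in\cP_t$ satisfies
\[\Tr(\mm_Q^{t+1})\le\inprod{\mm_P^t}{\mm_Q}\le\frac2N\sum_{j\in[N]}v_j^\top\mm_Qv_j\le\frac{2R^2}N\sum_{j\in[N]}\norm{v_j}_2^2\le4R^2\,\Tr(\mm_P^t).\]
The first inequality is Fact~\ref{fact:trace}, as $\mm_Q\preceq\mm_P$. The second uses the bounds for the differences and the last formula in \eqref{eq:mdef}. The third holds by Fact~\ref{fact:subset}, since for each $j$ the set $Q$ lies in a cell returned by $\Split(\cdot,v_j,R)$. The fourth uses the bounds for the basis vectors.

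Since $\Tr(\mm_T^0)=d$, induction gives $\Tr(\mm_P^D)\le(4R^2)^Dd\le(8R^2)^D$ for all $P\in\cP_D$.
\end{proof}

\subsection{Analysis of a single cut}\label{ssec:cut}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Rescaling $v$ does not change the law of the cut, so let $\norm v_2=1$. Write $s=|P|$ and $s'=|P'|$, and let the density of $\tau$ on $(a,b)$ be $2c|\tau|$. Let $z$ be the point of $[a,b]$ nearest to $\inprod v{\mus-\mu_P}$. These two numbers are always on the same side of $\tau$. Put $\ell_i=|Y_i-z|$.

The probability $q_i$ that a point $i\in P$ is not in $P'$ is the integral of $2c|\tau|$ over the interval between $z$ and $Y_i$. Among intervals of length $\ell_i$, this integral is smallest for the one centered at $0$. Also $|\tau|\le|\tau-z|+|z|$. Hence
\begin{equation}\label{eq:qi}
\tfrac12c\,\ell_i^2\;\le\;q_i\;\le\;c\Par{\ell_i^2+2|z|\ell_i}.
\end{equation}

\textit{All points.} Define $\rho>0$ by $\rho^2=\frac1s\sum_{i\in P}\ell_i^2$. The $Y_i$ have mean zero, so $\rho^2=z^2+\frac ns\,v^\top\mm_Pv$. Because $P$ is cut, $v^\top\mm_Pv>R^2$. Thus $\rho\ge|z|$ and $\rho\ge R\sqrt{n/s}\ge1$. By \eqref{eq:qi},
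\begin{equation}\label{eq:all}
\E[s-s']=\sum_{i\in P}q_i\ge\tfrac12cs\rho^2.
\end{equation}

\textit{Inliers.} As $Y_i\in[a,b]$, the choice of $z$ gives $\ell_i\le|\inprod v{X_i-\mus}|$. So $\sum_{i\in S\cap P}\ell_i^2\le|S|$ by Assumption~\ref{assume:s}, and $\sum_{i\in S\cap P}\ell_i\le|S|$ by Cauchy--Schwarz. By \eqref{eq:qi} and then \eqref{eq:all},
\[\E\,\big|S\cap(P\setminus P')\big|\le c(1+2|z|)|S|\le3c\rho|S|\le\frac{6|S|}{s\rho}\,\E[s-s']\le\frac{6|S|}{R\sqrt{ns}}\,\E[s-s'].\]
The lemma follows from $s-s'\le2\sqrt s\,(\sqrt s-\sqrt{s'})$.
\end{proof}

\subsection{Runtime analysis}\label{ssec:runtime}

\begin{lemma}\label{lem:runtime}
$\Partition(T,R,\delta)$ can be implemented in time $O(nd\log^2(nd)\log\frac{nd}\delta)$.
\end{lemma}
\begin{proof}
To run $\Split(P,v,R)$, sort the numbers $\inprod v{X_i}$ once, and store prefix sums of them and of their squares. Each recursive call concerns an interval of the sorted order, so its mean, variance, $a$ and $b$ take $O(1)$ time. We sample $\tau=\operatorname{sign}(U)\sqrt{|U|}$ with $U$ uniform on $(-a^2,b^2)$, and locate it by binary search. There are fewer than $|P|$ cuts, so the total time is $O(|P|(d+\log n))$.

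To sample from $\Nor(0,\mm_P^t)$, write $\mm_P=\mb^\top\mb$, where $\mb$ has rows $(X_i-\mu_P)^\top/\sqrt n$. Take $\mm_P^{t/2}g$ for even $t$ and $\mm_P^{(t-1)/2}\mb^\top g$ for odd $t$, where $g$ is a standard Gaussian vector of the matching dimension. This costs $O(D|P|d)$.

The cells are disjoint, so each of the $DN$ pairs $(t,j)$ costs $O(Dnd+n\log n)$ over all cells.
\end{proof}

\subsection{Full algorithm}\label{ssec:full}

Call a cell \emph{good} if it contains at least $\frac34|S|$ points of $S$. For $R=192$, Proposition~\ref{prop:partition}(a) and Markov's inequality show that a run of $\Partition$ has a good cell with probability at least $\frac34$. For constant success probability it would therefore be enough to return the means of the at most $\frac4{3\alpha}$ cells of size at least $\frac34\alpha n$. To reach probability $1-\delta$ with a list of size $O(1/\alpha)$, we repeat, and use the fact that good cells from different runs overlap.

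\begin{algorithm}[ht!]
\caption{$\Decode(T,\alpha,R,r,\delta)$}\label{alg:decode}
\begin{algorithmic}[1]
\STATE \textbf{Input:} dataset $T$, $\alpha,\delta\in(0,1)$, $R\ge1$, $r\in\mathbb N$. \textbf{Output:} at most $4/\alpha$ vectors.
\STATE Run $\Partition(T,R,\frac\delta{2r})$ independently $r$ times. Let $\mathcal C$ be the collection of all returned cells, where cells from different runs count as distinct.
\STATE For $P\in\mathcal C$, set $\Gamma(P)\gets\{Q\in\mathcal C:|P\cap Q|\ge\alpha n/2\}$ and $w(P)\gets\sum_{Q\in\Gamma(P)}|Q|$
\STATE Scan the cells with $w(P)\ge r\alpha n/4$ in decreasing order of $w$. \emph{Select} $P$ if $\Gamma(P)$ is disjoint from $\Gamma(P')$ for all previously selected $P'$.
\RETURN $\{\mu_P: P\text{ is selected}\}$
\end{algorithmic}
\end{algorithm}

The order of the scan matters only in Section~\ref{sec:cluster}. Let $\mathcal E$ be the event that $\normop{\mm_P}\le8R^2$ for all $P\in\mathcal C$. By Proposition~\ref{prop:partition}(b), $\Pr[\mathcal E]\ge1-\frac\delta2$.

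\begin{lemma}\label{lem:link}
Under Assumption~\ref{assume:s}, let $G$ be a good cell. Then $\Gamma(G)$ contains every good cell. If $\mathcal E$ holds, every cell $P$ with $\Gamma(P)\cap\Gamma(G)\ne\emptyset$ has $\norm{\mu_P-\mus}_2\le25R/\sqrt\alpha$.
\end{lemma}
\begin{proof}
Two good cells share at least $|S|/2\ge\alpha n/2$ points, which is the first claim. For the second, take $Q\in\Gamma(P)\cap\Gamma(G)$. Each set in the sequence $P,Q,G,S$ has $\normop{\mm}\le8R^2$, and consecutive sets share at least $\alpha n/2$ points. By Fact~\ref{fact:subset}, the means of two consecutive sets are both within $4R/\sqrt\alpha$ of the mean of their intersection. So $\norm{\mu_P-\mu_S}_2\le24R/\sqrt\alpha$, while $\norm{\mu_S-\mus}_2\le1$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\alpha,\delta\in(0,1)$, $R=192$, and $r=\lceil8\ln\frac2\delta\rceil$. Under Assumption~\ref{assume:s}, $\Decode$ returns at most $4/\alpha$ vectors, and with probability at least $1-\delta$ one of them is within $25R/\sqrt\alpha$ of $\mus$. Its runtime is
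\[O\Par{nd\,\log^2(nd)\,\log\frac{nd}\delta\,\log\frac2\delta}.\]
\end{theorem}
\begin{proof}
\textit{List size.} The cells in $\mathcal C$ have total size $rn$. The collections $\Gamma(P)$ of the selected cells are disjoint, and each has total size at least $r\alpha n/4$.

\textit{Error.} By Hoeffding's inequality, at least $r/2$ runs have a good cell, except with probability $e^{-r/8}\le\frac\delta2$. Suppose this and $\mathcal E$ both hold, and let $G$ be good. By Lemma~\ref{lem:link}, $w(G)\ge\frac r2\cdot\frac34\alpha n$, so $G$ is scanned. Hence some selected cell $P$, possibly $G$ itself, has $\Gamma(P)\cap\Gamma(G)\ne\emptyset$. Lemma~\ref{lem:link} bounds the error of $\mu_P$.

\textit{Runtime.} For each pair of runs, radix sorting the points by their two cell indices gives the sizes of all nonempty intersections in $O(n)$ time. So the work after Line 2 is $O(nr^2+nr\log(nr)+ndr)$. This and the $r$ applications of Lemma~\ref{lem:runtime} fit in the stated bound.
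\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Apply Fact~\ref{fact:csv} to the $\alpha n$ samples from $\dist$, with $\eta=\frac12$. Except with probability $e^{-\alpha n/64}$, Assumption~\ref{assume:s} holds with parameter $\alpha/2$ after the data is divided by $\sigma\sqrt{8(1+2d/(\alpha n))}=O(\sigma)$. Now use Theorem~\ref{thm:main} with $\delta=n^{-10}$.
\end{proof}

Theorem~\ref{thm:main} also covers the whole tradeoff in Theorem~6 of \cite{DKKLT22}, the formal version of their result. There $n=O(d^2)$, and for a parameter $\beta>0$ the runtime is $O(n^{1+2\beta}d\log^4d\log\frac1\delta+nd\log^2\frac1\delta\log\frac d\delta)$. In that range our runtime is $O(nd(r\log^3d+r^2\log^2d))$, which is within theirs because $2r^2\log^2d\le r\log^4d+r^3$.

\section{Clustering mixture models}\label{sec:cluster}

The cells built by $\Decode$ already group the points, so clustering needs no distance computations. We consider mixtures
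\begin{equation}\label{eq:mixture}
(1-\eps)\sum_{j\in[k]}\alpha_j\dist_j+\eps\,\dist_{\textup{adv}},\qquad k\ge2,\quad\sum_j\alpha_j=1,\quad\alpha_j\ge\alpha,\quad\eps\le\frac\alpha4,
\end{equation}
where $\dist_j$ has mean $\mus_j$ and covariance at most $\sigma^2\id$, and $\dist_{\textup{adv}}$ is arbitrary. Let $C_j$ be the set of samples drawn from $\dist_j$. We call these samples \emph{clean} and the rest \emph{outliers}.

\begin{algorithm}[ht!]
\caption{$\mathsf{Cluster}(T,k,\alpha,\sigma,\eta,\delta)$}\label{alg:cluster}
\begin{algorithmic}[1]
\STATE Divide the data by $\bar\sigma$, where $\bar\sigma^2=\frac{4\sigma^2}\eta(1+\frac{2d}{\alpha n})$
\STATE Run $\Decode(T,\frac\alpha2,R,r,\delta)$ with $R=48/\eta$ and $r=\lceil\eta^{-2}\ln\frac{2k}\delta\rceil$
\STATE Label each cell $Q$ by the earliest selected cell $P$ with $\Gamma(P)\cap\Gamma(Q)\ne\emptyset$, if there is one
\STATE For each selected $P$, let its \emph{class} be the set of points more than half of whose $r$ cells have label $P$
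\RETURN the $k$ largest classes
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:cluster}
Fix $\eta\in(0,\frac1{48}]$, and draw $n=\Omega(d/\alpha)$ samples from \eqref{eq:mixture}. Suppose the means $\mus_j$ are pairwise at least $C\sigma/\sqrt\alpha$ apart, for a large enough constant $C$ depending on $\eta$. With probability at least $1-\delta-O(k)e^{-\Omega(\alpha n)}$, the classes returned by Algorithm~\ref{alg:cluster} can be matched to the components so that all but a $48\eta$ fraction of the clean points lie in the class of their own component. The runtime is $O(nd\log^2n\log\frac n\delta\log\frac k\delta)$.
\end{theorem}
\begin{proof}
The labels and classes take $O(nr^2)$ time, so the runtime follows as in Theorem~\ref{thm:main}.

\textit{The sample.} Since $\alpha\le\frac12$, we have $\eps\le\frac18$. By Chernoff bounds and Fact~\ref{fact:csv}, the following hold for all $j$, except with probability $O(k)e^{-\Omega(\alpha n)}$. First, $|C_j|\ge\frac45\alpha n$. Second, the number of outliers is at most $\frac4{15}\alpha n\le\frac13|C_j|$. Third, after rescaling, some $S_j\subseteq C_j$ with $|S_j|\ge(1-\eta)|C_j|$ satisfies Assumption~\ref{assume:s} with center $\mus_j$ and parameter $\alpha/2$. Fix such a sample. Let $n'$ be the number of clean points, and call a cell \emph{$j$-good} if it is good for $S_j$.

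\textit{Few points stray.} A pair consisting of a point $i\in C_j$ and a run is \emph{stray} if the cell of $i$ in that run is not $j$-good. For one run, let $\xi=\min_P|S_j\setminus P|/|S_j|$. The stray fraction of $S_j$ is $\xi$ if $\xi\le\frac14$, and hence is always at most $4\xi$. By Proposition~\ref{prop:partition}(a), the expected stray fraction of $C_j$ is at most $\eta+48/R=2\eta$. By Hoeffding's inequality, with probability at least $1-\frac\delta2$ each $C_j$ has at most $3\eta r|C_j|$ stray pairs. Assume this and $\mathcal E$. Then the $j$-good cells have total size at least $\frac56r|C_j|$. So each of them has $w\ge\frac56r|C_j|$ and is scanned.

\textit{One label per component.} Let $P_j$ be the earliest selected cell such that $\Gamma(P_j)$ meets $\Gamma(G)$ for some $j$-good $G$. It is scanned no later than $G$, so $w(P_j)\ge\frac56r|C_j|$. By Lemma~\ref{lem:link} and the separation of the means, $\Gamma(P_j)$ is disjoint from $\Gamma(G')$ for every $j'$-good $G'$ with $j'\ne j$. In particular, the $P_j$ are distinct, and $\Gamma(P_j)$ contains no such $G'$. There are two cases.
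\begin{enumerate}
\item $\Gamma(P_j)$ contains a $j$-good cell. Then it meets $\Gamma(G)$ for every $j$-good $G$, so all $j$-good cells have label $P_j$. A point of $C_j$ outside the class of $P_j$ must stray in at least half of the runs, and at most $6\eta|C_j|$ points do.
\item $\Gamma(P_j)$ contains no $j$-good cell. Its cells cover $w(P_j)$ point--run pairs. At most $\frac13r|C_j|$ of these involve an outlier, and the others, at least $\frac12r|C_j|$, are stray. The $\Gamma(P_j)$ are disjoint and there are at most $3\eta rn'$ stray pairs. So the components in this case have total size at most $6\eta n'$.
\end{enumerate}
Call a point of $C_j$ \emph{misplaced} if it is outside the class of $P_j$. The two cases show that at most $12\eta n'$ points are misplaced.

\textit{Keeping $k$ classes.} Match each $P_j$ whose class is not returned to a different returned class whose label is not among $P_1,\dots,P_k$. Let $e_j$ count the misplaced points of $C_j$. Let $e_j'$ count the clean points in the matched class, all of which are misplaced. Comparing the sizes of the two classes gives $|C_j|-e_j\le e_j'+\frac13|C_j|$, that is, $|C_j|\le\frac32(e_j+e_j')$. Summing, these components hold at most $36\eta n'$ points. The total error is therefore at most $48\eta n'$.
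\end{proof}

Theorem~\ref{thm:introcluster} is the case $\alpha=1/k$, $\eps=0$, $\eta=1/4800$, and $\delta=n^{-10}$.

\end{document}
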